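# The maximal existence time of the pluriclosed flow on compact complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence conjecture of Streets and Tian in complex dimension two: on every compact complex surface, the pluriclosed flow stays smooth as long as its Aeppli class contains a metric. In particular, it exists for all time on every minimal surface of class VII, with no assumption on curves or spherical shells.

**Contents**

1. Introduction
2. Preliminaries
3. The Levi-Civita scalar curvature along the flow
4. Compact complex surfaces with an early singularity
5. The proof of Theorem 1.2
6. The construction of barriers on negative definite surfaces

## 1. Introduction

Geometric flows are a basic tool for finding canonical metrics on complex manifolds. For the Kähler–Ricci flow, Tian and Zhang [TZ] showed that the existence time is determined by cohomology. A non-Kähler Hermitian metric $\omega$ has several Ricci forms, and three of them matter here:

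(A) the Chern Ricci form $\mathrm{Ric}(\omega)$;

(B) the first Levi-Civita Ricci form $\mathrm{Ric}(\omega)-\frac12(\partial\partial^*\omega+\bar\partial\bar\partial^*\omega)$ of Liu and Yang [LY], whose trace is the Levi-Civita scalar curvature $s_{\rm LC}$;

(C) the $(1,1)$-part $\mathrm{Ric}(\omega)-(\partial\partial^*\omega+\bar\partial\bar\partial^*\omega)$ of the Bismut Ricci form.

Let $\omega_0$ be a pluriclosed metric on a compact complex manifold $X$, i.e. $\partial\bar\partial\omega_0=0$. Every compact complex surface has one. The *pluriclosed flow* of Streets and Tian [ST1] is
$$\partial_t\omega=-\mathrm{Ric}(\omega)+\partial\partial^*\omega+\bar\partial\bar\partial^*\omega,\qquad \omega(0)=\omega_0. \tag{1.1}$$
Its maximal existence time $t_*$ is at most
$$\tau^*=\sup\{t>0:\text{the Aeppli class }[\omega_0-t\,\mathrm{Ric}(\omega_0)]_{\rm A}\text{ contains a metric}\}.$$
Streets and Tian conjectured that $t_*=\tau^*$ [ST2, Conjecture 5.2]. This is the first step of a program to study class VII surfaces by the flow [S2]. The closest earlier results are the following.

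**Theorem 1.1.** *The equality $t_*=\tau^*$ holds if $X$ is*

1. *a Kähler manifold (Streets [S4]);*
2. *a minimal non-Kähler surface with $\kappa(X)\ge0$, or a standard Hopf surface (Garcia-Fernandez, Jordan and Streets [GJS]).*

Long-time existence is also known on certain quotients of Lie groups and torus bundles; see [FSV] and its references. These results do not cover minimal class VII surfaces with $b_2>0$, which motivated the conjecture.

He, Liu and Yang [HLY, Theorem 3.6] restricted the surfaces that carry Levi-Civita Ricci-flat metrics by an identity for the total scalar curvature. For a pluriclosed metric on a surface it reads
$$\int_X s_{\rm LC}\,dV+\|\bar\partial^*\omega\|^2=\int_X\mathrm{Ric}(\omega)\wedge\omega . \tag{1.2}$$
Thus a lower bound for $s_{\rm LC}$ bounds the torsion by a cohomological number. A similar bound holds along (1.1), where a weighted form of $s_{\rm LC}$ stays bounded below. We settle the conjecture for surfaces.

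**Theorem 1.2.** *Let $X$ be a compact complex surface and $\omega_0$ any pluriclosed metric. Then the solution of (1.1) is smooth on $[0,\tau^*)$.*

**Corollary 1.3.** *On a minimal non-Kähler surface, the pluriclosed flow exists for all time from every initial metric. On a non-minimal non-Kähler surface, its existence time is $\frac1{2\pi}\inf_E\int_E\omega_0$, where $E$ runs over the $(-1)$-curves.*

**Remark 1.4.** The main case is that of non-Kähler surfaces with no nonzero divisor of square zero. It includes the Inoue–Hirzebruch surfaces, the intermediate Kato surfaces, and any minimal class VII surface with $b_2>0$ and no global spherical shell. Shorter arguments for the other non-Kähler surfaces are included to complete the statement.

The proof controls the flow by one number $N$, which measures the degeneration of a weighted volume form. A torsion potential is bounded pointwise by a power of $N$. We show that it is also uniformly bounded in $L^2$. These two bounds give a barrier of size $O(\log N)$, and the barrier gives $\log N=o(\log N)$.

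**Remark 1.5.** Several ingredients come from elsewhere. Proposition 3.2 is a complex form of Streets' monotonicity formula for the weighted scalar curvature [S3]. The $(1,0)$-form potential and the torsion potential come from [S1]. The test function in (4.2) adapts that of [TZ]. With a Kähler reference metric, Proposition 4.1 recovers the surface case of [S4], and no originality is claimed for that case. Comparison with an auxiliary Monge–Ampère equation follows the spirit of [GPT], and the gluing in Section 6 is Demailly's [De].

Our estimates are not uniform as $t\to\infty$, so they do not produce curves.

**Question 1.6.** What are the pointed limits of (1.1) as $t\to\infty$ on a minimal class VII surface with $b_2>0$?

## 2. Preliminaries

### 2.1. The Chern connection on a surface

Write $dd^c=\sqrt{-1}\partial\bar\partial$. Let $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ be a pluriclosed metric on a compact surface $X$. Put $dV=\omega^2/2$ and $\Delta=\mathrm{tr}_\omega dd^c$. Let $\nabla,\bar\nabla$ be the $(1,0)$ and $(0,1)$ parts of the Chern connection, and set
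$$T_{ij\bar l}=\partial_ig_{j\bar l}-\partial_jg_{i\bar l},\qquad \theta_i=g^{p\bar q}T_{ip\bar q}.$$
Then $\partial\omega=\theta\wedge\omega$ and $\bar\partial^*\omega=\sqrt{-1}\theta$. For a $(1,0)$-form $\eta$ and a real $(1,1)$-form $\chi$, define
$$D\eta=\sqrt{-1}(\partial\bar\eta-\bar\partial\eta),\qquad \delta\eta=g^{i\bar j}\partial_{\bar j}\eta_i,\qquad \vartheta(\chi)_i=g^{p\bar q}(\partial_i\chi_{p\bar q}-\partial_p\chi_{i\bar q}).$$
Thus $D\partial f=2dd^c\,\mathrm{Re}f$, $\mathrm{tr}_\omega D\eta=2\,\mathrm{Re}\,\delta\eta$ and $\vartheta(\omega)=\theta$. Also $\vartheta$ kills closed forms. The equation $\bar\partial(\theta\wedge\omega)=0$ and Stokes' theorem give
$$\delta\theta=-|\theta|^2,\qquad \int\delta\eta\,dV=-\int\langle\eta,\theta\rangle dV,\qquad \int\Delta f\,dV=0. \tag{2.1}$$
In particular $s_{\rm LC}=s_{\rm C}-|\theta|^2$, where $s_{\rm C}=\mathrm{tr}_\omega\mathrm{Ric}(\omega)$.

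### 2.2. Aeppli classes on non-Kähler surfaces

By Theorem 1.1 we assume from now on that $X$ is non-Kähler, i.e. $b_1(X)$ is odd [BHPV].

**Lemma 2.1.** *There is a closed real $1$-form $a$ such that the exact form $\gamma=\frac12Da^{1,0}$ satisfies $\int\gamma\wedge\omega_0=1$. Every closed real $(1,1)$-form $\rho$ has $\int\rho^2\le0$. If equality holds, then $\rho\in\mathbb R\gamma+dd^cC^\infty(X)$.*

*Proof.* If $\int\rho\wedge\omega_0=0$, then $\rho-dd^cf$ is primitive for some $f$, and so $\int\rho^2=-\|\rho-dd^cf\|^2$.

Suppose that $\int Da^{1,0}\wedge\omega_0=0$ for all closed $a$. Then each class in $H^1(X,\mathbb R)$ has a representative with $Da^{1,0}=0$. So it is the real part of a unique closed holomorphic $1$-form, and $b_1$ is even. This contradiction gives $\gamma$. The other claims follow by subtracting a multiple of $\gamma$ from $\rho$. ∎

The number $\int\chi\wedge\gamma$ does not change if a closed form or a form $D\eta$ is added to $\chi$.

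**Theorem 2.2** (Buchdahl [Bu]). *Let $\chi$ be a real pluriclosed $(1,1)$-form on a compact surface. Suppose that $\int\chi^2>0$, that $\int\chi\wedge\omega>0$ for some pluriclosed metric $\omega$, and that $\int_C\chi>0$ for every irreducible curve with $C^2<0$. Then $\chi+dd^cf>0$ for some smooth $f$.*

Expanding $\int(\chi+A\gamma)^2$ gives the following.

**Corollary 2.3.** *Let $\chi$ be pluriclosed, with $\int\chi\wedge\gamma>0$ and $\int_C\chi>0$ whenever $C$ is irreducible and $C^2<0$. Then $\chi+A\gamma+dd^cf>0$ for some smooth $f$. The constant $A$ depends only on $\int\chi\wedge\gamma$ and an upper bound for $\|\chi\|_{L^2}$.*

We call $X$ *negative definite* if every nonzero divisor has negative square. In that case $X$ has finitely many curves, and $Z$ denotes their union. Otherwise $Z$ denotes the exceptional set of the map to the minimal model. In both cases $Z$ may be empty, and its intersection matrix is negative definite.

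Let $s_i$ be the defining sections of the components of $Z$, with fixed smooth norms. Let $\mathcal Z$ be the class of functions $f+\sum c_i\log|s_i|^2$ with $f$ smooth and $c_i\ge0$. Differential inequalities for such functions are understood away from their poles.

**Lemma 2.4.** *(1) Every pluriclosed metric $\chi$ with $\int\chi\wedge\gamma>0$ can be changed by a form $D\eta$ into a metric that is closed near $Z$.*

*(2) Suppose that $X$ is negative definite and $\chi$ is a pluriclosed form with $\int\chi\wedge\gamma>0$. Then $\chi+A\gamma+dd^cv>0$ for some $A$ and some $v\in\mathcal Z$ with $e^v$ smooth.*

*Proof.* (1) By Grauert's criterion, $Z$ contracts to normal points. The preimage $U$ of small Stein neighborhoods of these points has $H^1(U,K_U)=0$ by [GR], and $H^2(U,\mathcal O)=0$. Hence $\partial\chi=\sqrt{-1}\bar\partial\partial\eta=\partial D\eta$ on $U$ for some $\eta$. Cut $\eta$ off away from $Z$ and apply Corollary 2.3 to $\chi-D\eta$. The added form $A\gamma+dd^cf$ is closed and lies in the image of $D$.

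(2) Negative definiteness gives an effective divisor $Z'$ with $Z'\cdot C<0$ for every curve $C$. Let $\Theta_{Z'}$ be its curvature form. For a large integer $k$, apply Corollary 2.3 to $\chi-k\Theta_{Z'}$, and take $v=f+k\log|s_{Z'}|^2$. ∎

### 2.3. Potentials

Fix a pluriclosed metric $\hat\omega$, with Laplacian $\hat\Delta$, volume form $d\hat V$ and distance $d$. Norms in function spaces refer to $\hat\omega$ unless stated otherwise. Write $\langle f\rangle$ for the mean of $f$. After adding a constant, the Green function satisfies
$$f(x)-\langle f\rangle=-\int G(x,y)\hat\Delta f(y)\,d\hat V,\qquad 0\le G\le Cd^{-2},\qquad |\nabla_xG|\le Cd^{-3}. \tag{2.2}$$

**Lemma 2.5.** *Suppose $dd^cf=\chi_1-\chi_2+\chi_3$. Assume that $\chi_1,\chi_2\ge0$ are pluriclosed with $\int\chi_i\wedge\hat\omega\le B$, and that $\|\chi_3\|_{L^2}\le B$. Then*
$$\int_{B(x,r)}|\hat\Delta f|\,d\hat V\le CBr^2,\qquad \int e^{c|f-\langle f\rangle|/B}d\hat V\le C .$$

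*Proof.* For a nonnegative pluriclosed form $\chi$ in a coordinate ball, $r^{-2}\int_{|z|<r}\chi\wedge dd^c|z|^2$ is nondecreasing in $r$ [Sk]. This and Cauchy–Schwarz for $\chi_3$ give the first bound. The second follows from the first by (2.2) and the exponential estimate for Riesz potentials [GT, Lemma 7.20]. ∎

We also use Cherrier's theorem [Ch]: for a Hermitian metric $\chi$ and a smooth positive volume form $\mu$, the equation $(\chi+dd^ch)^2=e^h\mu$ has a smooth solution with $\chi+dd^ch>0$.

## 3. The Levi-Civita scalar curvature along the flow

In this section $t_*<\infty$. Constants may depend on the solution and on fixed choices, but never on $t\in[0,t_*)$.

### 3.1. Some evolution formulas

Let $\mathrm{Ric}^{(2)}$ be the second Chern Ricci tensor. By [ST1], the flow on a surface has the two forms
$$\dot\omega=-\mathrm{Ric}(\omega)-D\theta,\qquad \dot g=-\mathrm{Ric}^{(2)}+|\theta|^2g. \tag{3.1}$$
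Put $\Box=\partial_t-\Delta$, and call $v$ *caloric* if $\Box v=0$. Let $\mathcal G[h]$ be the solution of $\Box v=h$ with $v(0)=0$. Its value at $(x,t)$ is the integral of $h$ against a positive measure of mass $t$, so $\mathcal G$ satisfies the Cauchy–Schwarz inequality. Define
$$\rho_0=\mathrm{Ric}(\omega_0),\quad F=\log\frac{\omega^2}{\omega_0^2},\quad \psi=\mathcal G[|\theta|^2]\ge0,\quad W=F-2\psi,\quad Y=\partial\psi-\theta .$$
Then (2.1) and (3.1) give
$$\Box F=2|\theta|^2-\mathrm{tr}_\omega\rho_0,\qquad \Box W=-\mathrm{tr}_\omega\rho_0,\qquad \dot\omega=dd^cW-\rho_0+DY. \tag{3.2}$$

In a unitary frame put $(TA)_i=\sum T_{ip\bar k}A_{k\bar p}$. Since $T_{ij\bar l}=\theta_ig_{j\bar l}-\theta_jg_{i\bar l}$, the adjoint satisfies $TT^*=|\theta|^2$. For $(1,0)$-forms define
$$\mathcal L\eta=\partial\delta\eta-\vartheta(D\eta),\qquad \mathcal B\eta=\bar\nabla\eta+T^*\eta .$$

**Lemma 3.1.** *For time-dependent $(1,0)$-forms $\eta,\zeta$,*
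$$\Box\langle\eta,\zeta\rangle=\langle\dot\eta-\mathcal L\eta,\zeta\rangle+\langle\eta,\dot\zeta-\mathcal L\zeta\rangle-\langle\nabla\eta,\nabla\zeta\rangle-\langle\mathcal B\eta,\mathcal B\zeta\rangle .$$

*Proof.* In coordinates,
$$(\mathcal L\eta)_i=g^{p\bar q}\partial_p\partial_{\bar q}\eta_i+(\partial_ig^{p\bar q})\partial_{\bar q}\eta_p=g^{p\bar q}\nabla_p\nabla_{\bar q}\eta_i-(T\bar\nabla\eta)_i .$$
Expand $\Box\langle\eta,\zeta\rangle$. The term $\mathrm{Ric}^{(2)}$ that comes from commuting derivatives cancels the one in (3.1). Apart from the first three terms of the formula, what remains is
$$-\langle\bar\nabla\eta,\bar\nabla\zeta\rangle-\langle T\bar\nabla\eta,\zeta\rangle-\langle\eta,T\bar\nabla\zeta\rangle-|\theta|^2\langle\eta,\zeta\rangle=-\langle\mathcal B\eta,\mathcal B\zeta\rangle .\qquad∎$$

The weighted Levi-Civita scalar curvature is
$$R=s_{\rm C}+2\Delta\psi-|Y|^2=-\dot W-|Y|^2 .$$
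It equals $s_{\rm LC}$ at $t=0$.

**Proposition 3.2.** *We have $\Box R=\mathcal E$, where $\mathcal E=|\dot g-\mathcal BY|^2+|\nabla Y|^2$.*

*Proof.* Differentiating the definition of $\theta$ and using (3.2), we get $\dot\theta=\vartheta(DY)-T\dot g$. Also $\delta Y=\dot\psi$ by (2.1). Hence
$$\dot Y-\mathcal LY=T\dot g. \tag{3.3}$$
By Lemma 3.1,
$$\Box|Y|^2=2\,\mathrm{Re}\langle\dot g,T^*Y\rangle-|\nabla Y|^2-|\mathcal BY|^2.$$
Differentiating $\dot W=\mathrm{tr}_\omega(dd^cW-\rho_0)$ and using (3.2) gives
$$\Box\dot W=-|\dot g|^2+2\,\mathrm{Re}\langle\dot g,\bar\nabla Y\rangle.$$
Add the two equations. ∎

Set $C_0=1+\sup|s_{\rm LC}(\omega_0)|$ and $P=C_0-\dot W$. The maximum principle gives
$$R\ge-C_0,\qquad P\ge1+|Y|^2+\mathcal G[\mathcal E],\qquad W\le C,\qquad \int_0^tP\,ds=C_0t-W. \tag{3.4}$$

**Proposition 3.3.** *Let $\dot\xi=\partial\delta\xi-\lambda\theta$ with $\lambda\in\{0,1\}$, and put $S=\dot\xi-\mathcal L\xi$. Suppose that $\mathcal G[e^{2\psi}|S|^2]\le b^2$ on $X\times[0,t]$, with $b\ge1$. Then on this set*
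$$|\xi|\le Cb,\qquad |\delta\xi-\lambda\psi|\le Cb\sqrt P,$$
*where $C$ may depend on $\xi(0)$.*

*Proof.* Let $\mathcal D=|\nabla\xi|^2+|\mathcal B\xi|^2$. Lemma 3.1 gives
$$|\xi|^2+\mathcal G[\mathcal D]\le C+2\sup|\xi|\,\mathcal G[|S|].$$
Since $\mathcal G[|S|]\le Cb$, the left side is at most $Cb^2$.

Let $\mu=\delta\xi-\lambda\psi$. By (2.1), $\Box\mu=-\langle\bar\nabla\xi,\dot g\rangle$. Lemma 3.1 and (3.3) then give
$$\Box(\mu-\langle\xi,Y\rangle)=-\langle\mathcal B\xi,\dot g-\mathcal BY\rangle+\langle\nabla\xi,\nabla Y\rangle-\langle S,Y\rangle .$$
From $\Box e^{-2\psi}=-e^{-2\psi}(2|\theta|^2+4|\partial\psi|^2)$ we obtain $\mathcal G[e^{-2\psi}|Y|^2]\le1$. Therefore
$$|\mu|\le C+|\xi||Y|+\sqrt{\mathcal G[\mathcal D]\,\mathcal G[\mathcal E]}+b.$$
Now apply (3.4). ∎

**Corollary 3.4.** *The function $u=\mathcal G[\mathrm{tr}_\omega\gamma]$ satisfies, for every $\varepsilon>0$,*
$$|a^{1,0}+\partial u|\le C,\qquad |\dot u|\le C\sqrt P,\qquad |u|\le\varepsilon\sqrt{|W|}+C_\varepsilon .$$

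*Proof.* Take $\xi=a^{1,0}+\partial u$ and $\lambda=0$. Then $\delta\xi=\dot u$ and $S=0$, which gives the first two bounds. By (3.4),
$$|u(t)-u(t_0)|\le C\sqrt{(t-t_0)(C_0t-W)}.$$
Choose $t_0$ close to $t_*$. ∎

### 3.2. The total Levi-Civita scalar curvature

**Theorem 3.5.** *The following hold for all $t<t_*$.*

1. *Every real $v\in W^{1,2}$ satisfies $\int v^2|\theta|^2dV\le\int\big(4|\partial v|^2+(s_{\rm C}+C_0)v^2\big)dV$.*
2. *$\int(|\theta|^2+|\partial\psi|^2)dV\le C$ and $C^{-1}\le\mathrm{Vol}(\omega)\le C$.*
3. *For each $\varepsilon>0$ there is $L$, independent of $t$, such that $\{|F|+|W|>L\}$ has $\omega$-volume at most $\varepsilon$.*

*Proof.* Integration by parts with (2.1) gives
$$\int\big(Rv^2+|v\partial\psi+2\partial v|^2\big)dV=\int\big(s_{\rm LC}v^2+4|\partial v|^2\big)dV .$$
This proves (1). Taking $v=1$ and using (1.2), we get
$$\int(|\theta|^2+|\partial\psi|^2)dV\le\int\rho_0\wedge\omega+C_0\mathrm{Vol}(\omega).$$
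The degree $\int\rho_0\wedge\omega$ is affine in $t$. Since
$$\frac d{dt}\mathrm{Vol}(\omega)=2\int|\theta|^2dV-\int\rho_0\wedge\omega,$$
Gronwall's inequality gives the upper bounds in (2).

Next, by (2.1) and Corollary 3.4,
$$1=\int\gamma\wedge\omega=-\int\langle a^{1,0}+\partial u,\theta\rangle dV\le C\Big(\mathrm{Vol}(\omega)\int|\theta|^2dV\Big)^{1/2}.$$
Hence $\frac d{dt}\mathrm{Vol}\ge c/\mathrm{Vol}-C$, which gives the lower bound.

For (3), fix $t_0<t_*$ and $L>\sup_{X\times[0,t_0]}\psi$. Let $k$ be a translate of a fixed cutoff function that increases from $0$ to $1$ on $[L,L+1]$. Since $\dot F=\dot W+2\dot\psi$,
$$\frac d{dt}\int k(\psi)dV=\int\big[(k'+2k)|\theta|^2-(k''+2k')|\partial\psi|^2+k\dot W\big]dV\le C.$$
Here $C$ is independent of $L$ and $t_0$. So $\{\psi>L+1\}$ has volume at most $C(t_*-t_0)$. The set $\{F<-L\}$ has volume at most $Ce^{-L}$. Outside these two sets, $F$ and $W$ are bounded in terms of $L$. ∎

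## 4. Compact complex surfaces with an early singularity

In Sections 4 and 5 we suppose, for a contradiction, that $t_*<\tau^*$. Fix $t'\in(t_*,\tau^*)$. By Lemma 2.4 there is a metric
$$\hat\omega=\omega_0-t'\rho_0+D\eta_0$$
that is closed on a small open neighborhood of $Z$. Let $K$ be the complement of this neighborhood. Note that $\int\hat\omega\wedge\gamma=1$. Put
$$\hat\omega_t=(1-t/t')\omega_0+(t/t')\hat\omega,\qquad \Lambda=\mathrm{tr}_\omega\hat\omega,\qquad N=N(t)=2+\sup_{K\times[0,t]}e^{-W}.$$
Fix $c_0>0$ with $\hat\omega_t\ge2c_0\hat\omega$.

### 4.1. Estimates in terms of $N$

**Proposition 4.1.** *At time $t$ we can write $\omega=\hat\omega_t+D\alpha$, with*
$$e^F+|F|+|\partial\alpha|_{\hat\omega}\le N^C,\qquad \Lambda\le\exp(N^C).$$
*Moreover $N(t)\to\infty$ as $t\to t_*$.*

*Proof.* We work on $X\times[0,t_1]$, with $N=N(t_1)$.

*Step 1: the trace.* Put $\xi=-\eta_0-\int_0^t\theta\,ds+\partial\sigma$. Here the complex function $\sigma$ solves the linear heat equation $\dot\sigma=\delta\xi$ with $\sigma(0)=0$. Then $\dot\xi=\partial\delta\xi-\theta$. Let $\mu=\delta\xi-\psi$. Integrating (3.1) gives
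$$\omega=\hat\omega+(t'-t)\rho_0+D\xi+dd^c\phi,\qquad \phi=\int_0^t(W-2\,\mathrm{Re}\,\mu)\,ds. \tag{4.1}$$
Taking the trace of (4.1) and using (3.2), we find
$$\Box\big(\phi+(t'-t)W+2t\big)=\Lambda+2\psi. \tag{4.2}$$
Thus $\Phi=\mathcal G[\Lambda]$ satisfies $\Phi\le C+2\int_0^t|\mu|\,ds$. Also $|W|\le C\Phi$ by (3.2).

By (4.1), $S=\vartheta(D\xi)-\theta=-\vartheta(\hat\omega)$. This form is supported in $K$. Diagonalizing $\omega$ with respect to $\hat\omega$ shows that $|S|^2\le Ce^{-F}\Lambda$. Hence $e^{2\psi}|S|^2\le CN\Lambda$.

Let $\Phi_K=1+\sup_{K\times[0,t_1]}\Phi$. The function $\mathcal G[e^{2\psi}|S|^2]$ is caloric off $K$, so it is at most $CN\Phi_K$ everywhere. Proposition 3.3 and (3.4) give
$$\Phi\le C\sqrt{N\Phi_K(1+|W|)} .$$
On $K$ we have $1+|W|\le CN$, so $\Phi_K\le CN^2$. Then $|W|\le C\Phi$ gives $\Phi+|W|\le CN^3$ on $X$.

The Chern–Lu formula for the identity map, with the second equation in (3.1), gives $\Box\log\Lambda\le C\Lambda$. Therefore $\log\Lambda\le C+C\Phi\le N^C$.

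*Step 2: the volume form and the torsion potential.* Write $\beta=\partial\xi=b\,dz^1\wedge dz^2$, and put $s^2=|\beta|^2=|b|^2/\det g$. By (4.1),
$$T_{12\bar q}=\hat T_{12\bar q}+\partial_{\bar q}b.$$
We have $\theta_1=g^{2\bar q}T_{12\bar q}$ and $\theta_2=-g^{1\bar q}T_{12\bar q}$. So $\dot\beta=-\partial\theta$ reads
$$\dot b=\partial_p(g^{p\bar q}T_{12\bar q})=g^{p\bar q}\nabla_pT_{12\bar q}.$$
The second equality uses $g^{p\bar q}\theta_pT_{12\bar q}=0$. Since $\Box\log\det g=2|\theta|^2$, it follows that
$$\Box s^2\le2Js-|\nabla\beta|^2-|\bar\nabla\beta|^2-2|\theta|^2s^2, \tag{4.3}$$
where
$$J=|g^{p\bar q}\nabla_p\hat T_{12\bar q}|(\det g)^{-1/2}\le C1_Ke^{-F/2}\big(\Lambda+|\partial F|\Lambda^{1/2}\big).$$

On $K$ we have $e^{-F}\le N$ and $e^{2\psi}\le Ne^F$. Hence
$$e^{\psi/2}(J+|S|^2)\le CN1_K\big(\Lambda+e^{-F/2}|\partial F|^2\big).$$
The nonnegative function $k=\log(1+N^{-1/2}e^{-F/2})$ is decreasing and convex in $F$. By (3.2),
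$$\Box k\le C\Lambda-\tfrac1{16}N^{-1/2}1_Ke^{-F/2}|\partial F|^2.$$
Together with Step 1, this shows
$$\mathcal G[e^{\psi/2}(J+|S|^2)]\le N^C. \tag{4.4}$$
In particular, (4.3) gives $s\le N^C$.

We now use three elementary inequalities:
$$|\partial s^2|\le s(|\nabla\beta|+|\bar\nabla\beta|),\qquad 2s^2|\nabla\beta||\bar\nabla\beta|\le|\nabla\beta|^2+s^4|\bar\nabla\beta|^2,\qquad \big||\bar\nabla\beta|-|\theta|\big|\le|S|.$$
With (4.3) they give
$$\Box\log(1+s^2)\le J-|\theta|^2+\frac{s^2-1}{s^2+1}\big(|\bar\nabla\beta|^2-|\theta|^2\big)\le J+3|S|^2-\tfrac12|\theta|^2 .$$
Therefore
$$\Box\big(e^{\psi/2}(1+s^2)\big)\le N^Ce^{\psi/2}(J+|S|^2).$$
By (4.4), $e^\psi\le N^C$. This bounds $e^F$, $|F|$ and $|\beta|_{\hat\omega}$ by $N^C$. Take $\alpha=\xi+(1-t/t')\eta_0+\frac12\partial\phi$.

*Step 3: blow-up of $N$.* Suppose $N$ is bounded. Then $\omega$ is uniformly equivalent to $\hat\omega$, and $\beta$ is bounded. Locally write $\partial\hat\omega=\bar\partial\hat\beta$. Then $\hat\beta+\sqrt{-1}\beta$ is a bounded $\bar\partial$-potential for $\partial\omega$, with time derivative $-\partial\bar\partial^*\omega$.

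Under these hypotheses, the local estimate of Jordan and Streets [JS, Theorem 1.2] bounds all derivatives of $\omega$; see also [S1, Theorem 1.7]. The flow then extends past $t_*$, which is impossible. ∎

### 4.2. Estimates independent of $N$

**Lemma 4.2.** *Fix $t<t_*$. Let $\chi$ satisfy the hypotheses of Theorem 2.2, with $\int\chi^2\ge1$. Let $V$ be a function with $-V\in\mathcal Z$ and $e^{-V}$ smooth. Suppose that, for some $B\ge1$,*
$$\mathrm{tr}_\omega(\chi+dd^cV)\le B,\qquad V\ge-B(1+|W|).$$
*Then there is a smooth $h$ with*
$$\chi+dd^ch>0,\qquad h\le V+C_B,\qquad \langle h\rangle\ge-C_B(1+\|\hat\Delta h\|_{L^1}).$$

*Proof.* For $\nu>0$, the theorems of Buchdahl and Cherrier give a solution of
$$(\chi+dd^ch)^2=e^h(e^{-V}+\nu)\omega^2,\qquad \chi+dd^ch>0.$$
At a maximum point of $h-V$, the trace of $\chi+dd^ch$ is at most $B$. The arithmetic-geometric mean inequality then gives $e^{h-V}\le B^2/4$ on $X$.

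Since $h$ is $\chi$-plurisubharmonic, this bounds $\sup h$ independently of $\nu$. Also $\int(\chi+dd^ch)^2=\int\chi^2\ge1$. So for small $\nu$ we have $\int e^{h-V}\omega^2\ge\frac12$. Hence $h-V\ge-C$ on a set of $\omega$-volume at least $c_B$.

By Theorem 3.5(3), $|F|+|W|\le C_B$ on at least half of this set. Thus $h\ge-C_B$ on a set of $\hat\omega$-volume at least $c_B$. Finally, $\|h-\langle h\rangle\|_{L^1}\le C\|\hat\Delta h\|_{L^1}$ by (2.2). ∎

**Proposition 4.3.** *The mass $\int\omega\wedge\hat\omega$ is bounded. There is a decomposition*
$$\omega=\hat\omega_t+\kappa\gamma+D\alpha'+dd^c\varphi \tag{4.5}$$
*and a constant $p_0>0$ such that*
$$|\kappa|+\|\alpha'\|_{W^{1,2}}\le C,\qquad \|\alpha'\|_{W^{1,8}}\le N^C,$$
$$\varphi\le C\log N,\qquad \int\big(e^{p_0|\varphi|}+e^{p_0|W|}\big)d\hat V\le C .$$

*Proof.* Let $M(t)=1+\int\omega\wedge\hat\omega$. Take $\chi=k\omega-\rho_0$ with $k$ large and fixed. By Theorem 3.5(2), $\int\chi^2\ge1$ and $\int\chi\wedge\omega>0$. The integrals of $\chi$ over curves are positive because $t+1/k<t'$. Also
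$$\mathrm{tr}_\omega(\chi+dd^cW)=2k+\dot W\le C.$$
So Lemma 4.2 applies with $V=W$. The resulting $h$ has $\|\hat\Delta h\|_{L^1}\le CM$. Hence
$$\int|W|\,d\hat V\le CM(t).$$

On the other hand, (3.2), Stokes' theorem and (3.4) give
$$\dot M\le C+C\int|Y|_{\hat\omega}\,d\hat V\le C\Big(M\int P\,d\hat V\Big)^{1/2}.$$
Integrating in time and using (3.4) again, we obtain
$$\sqrt{M(t)}\le\sqrt{M(t_0)}+C\sqrt{(t-t_0)M(t)}.$$
Taking $t_0$ close to $t_*$ shows that $M$ is bounded. Lemma 2.5, applied to $h$, now gives the exponential bound for $W$.

By Hodge theory for $\partial$, choose $\alpha'$ with $\partial\alpha'=\partial\alpha$ and $\|\alpha'\|_{W^{1,p}}\le C\|\partial\alpha\|_{L^p}$ for $p=2,8$. The form $D(\alpha-\alpha')$ is exact. So Lemma 2.1 gives (4.5), with $\langle\varphi\rangle=0$.

Put $b^2=\int\partial\alpha\wedge\overline{\partial\alpha}$. Stokes' theorem gives $\int(D\alpha')^2=-2b^2$. Pairing (4.5) with $\hat\omega$ gives $|\kappa|\le C(1+b)$. Squaring (4.5) gives
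$$0<\int\omega^2\le C(1+b)+2\kappa-2b^2 .$$
Hence $b$ and $\kappa$ are bounded. Lemma 2.5 gives the exponential bound for $\varphi$.

Finally, $-\hat\Delta\varphi\le C+C|D\alpha'|_{\hat\omega}$. Splitting the integral in (2.2) at distance $r$ gives
$$\varphi\le C+C\sqrt{\log(1/r)}\,\|D\alpha'\|_{L^2}+Cr\|D\alpha'\|_{L^4}.$$
Take $r=N^{-C}$. ∎

### 4.3. A mean value inequality

Put $\mathcal Q(v)=\int\big(|\partial v|^2+(1+\Lambda)v^2\big)dV$.

**Lemma 4.4.** *Every real $v\in W^{1,2}$ satisfies*
$$\int v^2(|\theta|^2+|\partial F|^2)dV+\|v^2\|_{L^{4/3}(dV)}\le N^C\mathcal Q(v).$$

*Proof.* Let $k=8+\sup F-F$. Then $8\le k\le N^C$ and $s_{\rm C}=\mathrm{tr}_\omega\rho_0+\Delta k$. By (2.1), $\int\langle\partial(v^2k^3),\theta\rangle dV=0$, and so
$$\int v^2k^2\Delta k\,dV=\mathrm{Re}\int\big(-2kv^2|\partial k|^2-2vk^2\langle\partial k,\partial v\rangle+\tfrac23vk^3\langle\partial v,\theta\rangle\big)dV .$$
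Apply Theorem 3.5(1) to $vk$. This gives
$$\int v^2\big(k^2|\theta|^2+(2k-8)|\partial F|^2\big)dV\le N^C\Big(\mathcal Q(v)+\int|v||\partial v|(|\theta|+|\partial F|)dV\Big).$$
Cauchy–Schwarz now bounds the first term in the statement.

For the second, apply the Sobolev embedding $W^{1,1}\subset L^{4/3}$ of $\hat\omega$ to $v^2e^{F/2}$. We have $\mathrm{tr}_{\hat\omega}\omega\le Ce^F\Lambda$ and $e^{-F/2}\le C\Lambda$. Therefore
$$\|v^2e^{F/2}\|_{L^{4/3}}\le C\int\big((|v||\partial v|+v^2|\partial F|)\Lambda^{1/2}+v^2\Lambda\big)dV\le N^C\mathcal Q(v).$$
Since $e^F\le N^C$, the left side is at least $N^{-C}\|v^2\|_{L^{4/3}(dV)}$. ∎

**Proposition 4.5.** *There is a constant $C_1$ with the following property. Suppose $U\in\mathcal Z$ and*
$$\Delta U\ge\Lambda-N+\mathrm{tr}_\omega D\zeta,\qquad |\zeta|_{\hat\omega}\le N^{-C_1}.$$
*Then for each $p_1>0$,*
$$\sup U\le C_{p_1}\log N+\frac1{p_1}\log\int e^{p_1U}d\hat V .$$

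*Proof.* Let $v=e^{pU/2}$, $L=\int v^2dV$ and $\iota=\sup|\zeta|_{\hat\omega}\le1$. Multiply the inequality by $v^2$ and integrate by parts using (2.1). This is legitimate because $v$ vanishes to positive order at the poles of $U$. Since $|\zeta|\le\iota\Lambda^{1/2}$, Lemma 4.4 gives
$$\min(1,4/p)\,\mathcal Q(v)\le2NL+\iota N^C\Big(\mathcal Q(v)\int\Lambda v^2dV\Big)^{1/2}. \tag{4.6}$$

First use $\Lambda\le\exp(N^C)$ in (4.6). With Lemma 4.4, we find a constant $C_2$, independent of $C_1$, such that
$$\|v^2\|_{L^{4/3}(dV)}\le p^2\exp(N^{C_2})L\qquad(p\ge1). \tag{4.7}$$

Next use $\int\Lambda v^2dV\le\mathcal Q(v)$. If $C_1$ is large, the last term of (4.6) can be absorbed whenever $p\le N^{C_2}$. Hence
$$\|v^2\|_{L^{4/3}(dV)}\le N^CL\qquad(p\le N^{C_2}). \tag{4.8}$$

Iterate over $p=p_1(4/3)^j$, using (4.8) as long as it applies and (4.7) afterwards. The steps that use (4.8) cost a factor $N^{C/p_1}$. The other steps cost a bounded factor, since their exponents satisfy $\sum1/p\le4N^{-C_2}$. Thus
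$$\sup e^U\le CN^{C/p_1}\|e^U\|_{L^{p_1}(dV)}.$$
It remains to use $dV\le N^Cd\hat V$. ∎

## 5. The proof of Theorem 1.2

We need the following result. It does not involve the flow, and it is proved in Section 6.

**Theorem 5.1.** *Let $X$ be negative definite, let $K\subset X\setminus Z$ be compact, and let $\varepsilon,B>0$. There is a constant $C$ with the following property. Suppose $\eta$ is a smooth $(1,0)$-form with*
$$\|D\eta\|_{L^2}\le B,\qquad \|D\eta\|_{C^1}\le M,\qquad M\ge2.$$
*Then there are $f\in\mathcal Z$ and $A\in[-C,C]$ such that*
$$\varepsilon\hat\omega+A\gamma+D\eta+dd^cf\ge0,\qquad \sup_Xf\le C\log M,\qquad \inf_Kf\ge-C\log M .$$

*Proof of Theorem 1.2.* We keep the assumption $t_*<\tau^*$, so that $N\to\infty$. Let $\pi:X\to X_0$ be the map to the minimal model.

If $X$ is not negative definite, then by Lemma 2.1 it has a nonzero divisor of square zero, and so does $X_0$. By the classification of surfaces [BHPV], either $c_1^2(X_0)=0$, or $X_0$ is of class VII with $b_2>0$. In the latter case, Enoki's theorem [En] says that such a divisor exists only on the Enoki surfaces, which are described below. So there are three cases.

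**(1) $X$ is negative definite.** Fix an integer $q\ge1$. Only constants written with a subscript $q$ depend on it.

By Lemma 2.4(2), there are $A_q$ and $v_q\in\mathcal Z$ with $\rho_0\le q^{-1}\hat\omega+A_q\gamma+dd^cv_q$. Put
$$V=q(W-v_q+A_qu).$$
We have $\Delta W=\dot W+\mathrm{tr}_\omega\rho_0$ and $\Delta u=\dot u-\mathrm{tr}_\omega\gamma$. So Corollary 3.4 gives
$$\Delta V\le\Lambda+q(\dot W+A_q\dot u)\le\Lambda+C_q-\tfrac12P,\qquad V\ge-C_q(1+|W|). \tag{5.1}$$

Take $\chi=k\omega-\hat\omega$, with $k$ large and independent of $q$ and $t$. The volume and mass bounds give $\int\chi^2\ge1$ and $\int\chi\wedge\omega>0$. The integrals of $\chi$ over curves are positive because $\hat\omega_t\ge2c_0\hat\omega$.

By (5.1), Lemma 4.2 gives $h$ with $h\le V+C_q$ and $\langle h\rangle\ge-C_q$. Lemma 2.5 applies to $h$ with a constant $B$ independent of $q$. After decreasing $p_0$ independently of $q$, we obtain
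$$\int e^{-p_0V}d\hat V\le C_q. \tag{5.2}$$

We now turn (5.2) into a pointwise bound. The form $\alpha'$ in (4.5) has $C^{1/2}$-norm at most $N^C$. Mollify it at a scale equal to a large negative power of $N$. This gives $\eta$ such that
$$\|\eta\|_{W^{1,2}}\le C,\qquad\|\eta\|_{C^2}\le N^C,\qquad |\zeta|_{\hat\omega}\le N^{-C_1},\quad\text{where }\zeta=\tfrac2{c_0}(\alpha'-\eta).$$
Let $f$ and $A$ be given by Theorem 5.1 with $\varepsilon=c_0$. By (4.5),
$$dd^c(f-\varphi)\ge c_0\hat\omega-\omega+(\kappa-A)\gamma+D(\alpha'-\eta).$$
Define
$$U=-V+\tfrac2{c_0}\big(f-\varphi+(\kappa-A)u\big)\in\mathcal Z .$$
Then (5.1) and Corollary 3.4 give
$$\Delta U\ge\Lambda-C_q+\tfrac12P-C\sqrt P+\mathrm{tr}_\omega D\zeta .$$
So Proposition 4.5 applies once $N$ is large in terms of $q$.

We have $f\le C\log N$ and $|u|\le C(1+|W|)$. By Hölder's inequality, (5.2) and Proposition 4.3, there is $p_1>0$, independent of $q$, with $\int e^{p_1U}d\hat V\le C_qN^C$. Therefore
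$$\sup U\le C\log N+C_q .$$
On $K$ we have $f-\varphi\ge-C\log N$, $v_q\ge-C_q$ and $|u|\le C\sqrt{\log N}$. Since $\dot W\le C_0$, we also have $\sup_K(-W(t))\ge\log N-C$ for large $N$. It follows that
$$q\log N\le C\log N+C_q\sqrt{\log N}+C_q .$$
For $q>C$ this contradicts $N\to\infty$.

**Notation for the other two cases.** Here $Z$ is the exceptional set of $\pi$. Fix a Hermitian metric $\omega'$ on $X_0$, and omit pullbacks from the notation. Put
$$V=\log\frac{\omega'^2}{\omega_0^2}-W,\qquad m=\sup_{X\times[0,t_1]}V .$$
Then $V=-\infty$ on $Z$, and $\Box V=\mathrm{tr}_\omega\mathrm{Ric}(\omega')$ off $Z$. Also $m\to\infty$ as $t_1\to t_*$.

We may take $X\setminus K$ to be the preimage of small balls. There $a=df$ for some $f$, and $u+f$ is caloric. On $K$ we have $|W|\le m+C$. So Corollary 3.4 and the maximum principle give
$$\sup_{X\times[0,t_1]}|u|=o(\sqrt m). \tag{5.3}$$

**(2) $X$ is not negative definite and $c_1^2(X_0)=0$.** By Lemma 2.1, $\mathrm{Ric}(\omega')=c\gamma+dd^cf$ on $X$. So $V+f-cu$ is caloric off $Z$, and hence bounded above. By (5.3), $m\le C+o(\sqrt m)$. This is a contradiction.

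**(3) $X_0$ is an Enoki surface.** We recall the construction in [En]. The surface $X_0$ has $b_1=1$ and an infinite cyclic cover $\tilde X_0\supset\mathbb C\times\mathbb C^*$. The deck group is generated by
$$\Gamma(z,w)=(w^nz+Q(w),\lambda w),\qquad 0<|\lambda|<1,\quad n\ge1,$$
where $Q$ is a polynomial. The function $w$ extends holomorphically to $\tilde X_0$, and $z$ extends meromorphically. The complement of $\mathbb C\times\mathbb C^*$ is the chain of curves $\{w=0\}$. Coordinates at its nodes are $(zw^{i+1},z^{-1}w^{-i})$ for $0\le i<n$, and their translates by $\Gamma$.

Put $\ell=\log|w|^2$, $k=-\log|\lambda|^2$ and $b=n/(2k)$. On the cover of $X$, let $u_0$ be a primitive of a multiple $ca$ of $a$, with $u_0\circ\Gamma=u_0-k$. Then $\tilde u=u_0+cu$ is caloric, and $|\partial\tilde u|\le C$. The functions
$$y_0=u_0-\ell,\qquad y=\tilde u-\ell$$
descend to $X\setminus\{w=0\}$. Normalize $u_0$ so that $y_0\ge1$.

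Fix a small $\varepsilon>0$ and put $r=\varepsilon\sqrt m$. We take $m$ large in terms of $\varepsilon$, so that $r\ge1$ and, by (5.3), $|y-y_0|\le r$. The constants below are independent of $\varepsilon$.

*Away from the chain.* We have $\Gamma^*(dz\wedge dw)=\lambda w^ndz\wedge dw$. So the function
$$H=\log|dz\wedge dw|^2_{\omega'}+b\ell^2+(\tfrac n2-1)\ell$$
is $\Gamma$-invariant. On a compact fundamental domain one sees that $|H-by_0^2|\le Cy_0$. Put $L=2\sqrt m/\varepsilon$, and define
$$\Psi=V+H-by^2-C_3r\big(2y-\sqrt{L^2+y^2}+L\big).$$
For a large fixed $C_3$,
$$-Cr(y_0+r)\le\Psi-V\le-ry_0+Cr^2 .$$
Thus $\Psi\le Cr^2$ at $t=0$, and also wherever $|y|\ge L$. Where $|y|\le L$, we use $\partial\ell=\partial\tilde u-\partial y$ to get
$$\Box\Psi\le2b(|\partial y|^2-|\partial\ell|^2)-C^{-1}\varepsilon^2|\partial y|^2\le C\varepsilon^{-2}.$$
For large $m$, the maximum principle gives
$$V\le Cr(y_0+r). \tag{5.4}$$

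*Near the chain.* Fix $R_0>4\sup_{|w|\le1}|Q|$. The boundary of the bidisc $\{|z|\le R_0,\ |w|\le\frac14\}$ is compact in $\tilde X_0$ and separates its two ends. Since $\Gamma$ maps the bidisc into itself, $u_0$ is bounded above on it.

Let $\mathcal N$ be the closure in $\tilde X_0$ of $\{|z|\ge R_0,\ 0<|w|\le\frac14\}$. Its part $\mathcal N_0$ where $|z\circ\Gamma|\le R_0$ is compact. The nodal coordinates show that $\Omega=dz\wedge dw/z$ is holomorphic and nowhere zero near $\mathcal N_0$.

On $\mathcal N$ we have $|z\circ\Gamma|\le|z|/2$. So the forward orbit of a point of $\mathcal N$ with $w\ne0$ stays in $\mathcal N$ until it reaches $\mathcal N_0$. At each such step,
$$\Gamma^*\Omega=\lambda\big(1-Q(w)/(z\circ\Gamma)\big)\Omega,$$
and the modulus of this factor is bounded above and below. Hence
$$\big|\log|\Omega|_{\omega'}^2\big|\le C(1+|u_0|)\quad\text{on }\mathcal N .$$

Now let $t\le t_1$ and $5\sqrt m\le y_0(x)<\infty$. Choose a lift of $x$ with $|u_0-4\sqrt m|\le k$. This lift has $|w|\le\frac14$ and lies outside the bidisc, so it lies in $\mathcal N$. Put $s=\tilde u(x,t)$. On $\mathcal N\times[0,t_1]$ consider
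$$\Psi'=V+\log|\Omega|^2_{\omega'}-(\tilde u-s)^2,\qquad \Box\Psi'=2|\partial\tilde u|^2\le C .$$
Where $|\tilde u-s|\ge2\sqrt m$, we have $\Psi'\le0$. The remaining region is relatively compact, has $\sqrt m\le u_0\le7\sqrt m$, and misses $\{|z|=R_0\}$. On its boundary part $\{|w|=\frac14\}$ we have $y_0\le8\sqrt m$, so $V\le C\varepsilon m$ there by (5.4). The maximum principle gives
$$V(x,t)\le C\varepsilon m+C\sqrt m.$$

For $y_0\le5\sqrt m$, the same bound follows directly from (5.4). By continuity, $m\le C\varepsilon m+C\sqrt m$. For small $\varepsilon$ this contradicts $m\to\infty$.

All three cases are impossible, so $t_*=\tau^*$. ∎

*Proof of Corollary 1.3.* By Corollary 2.3, the class $[\omega_0-t\rho_0]_{\rm A}$ contains a metric exactly when
$$\int_C\omega_0+2\pi t\,K_X\cdot C>0$$
for every irreducible curve with $C^2<0$. By adjunction, such a curve has $K_X\cdot C\ge0$ unless it is a $(-1)$-curve, in which case $K_X\cdot C=-1$. Now apply Theorem 1.2. ∎

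## 6. The construction of barriers on negative definite surfaces

It remains to prove Theorem 5.1. Here $X$ is negative definite and $\int\hat\omega\wedge\gamma=1$. Around each point we use a unit coordinate ball in which $\hat\omega$ is uniformly comparable to the Euclidean metric. Constants $\hat C$ depend only on $\hat\omega$ and the charts.

**Lemma 6.1.** *For $x\in X$ and $\lambda>0$, there are $r_0\in(0,1)$ and a pluriclosed metric $\chi$ such that*
$$\int\chi\wedge\gamma=1,\qquad \chi\ge\lambda r_0^{-2}dd^c|z|^2\quad\text{on }\{|z|\le r_0\},$$
*where $z$ is the coordinate centered at $x$.*

*Proof.* Blow up $x$, with exceptional curve $E$. Let $Z'$ be as in the proof of Lemma 2.4. For large $k$, the form $\hat\omega-k\Theta_{Z'}-8\lambda\Theta_E$ has positive integral on every curve of the blow-up. Apply Corollary 2.3 there, with the pullback of $\gamma$.

We obtain a form $\chi_0=\hat\omega-k\Theta_{Z'}+A\gamma$ on $X$ and a function $f$, smooth off $x$, with
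$$\chi_0+dd^cf>0\ \text{ off }x,\qquad f=8\lambda\log|z|^2+O(1)\ \text{ near }x.$$
Put $f_r=4\lambda\log(|z|^2+r^2)+C'|z|^2-C''$. Choose $C'$ so that $\chi_0+C'dd^c|z|^2>0$. Then choose $C''$ so that $f_r<f-1$ near $|z|=1$ for all $r\le1$.

For small $r_0$ we have $f_{r_0}>f+1$ on $\{|z|\le r_0\}$. Let $\tilde f$ be the regularized maximum of $f$ and $f_{r_0}$, extended by $f$ outside the ball. Then $\chi=\chi_0+dd^c\tilde f$ has the required properties. ∎

**Lemma 6.2.** *For each $\varepsilon>0$ there are $C$ and $r_1\in(0,\frac12)$ with the following property. For $y\in X$ and $0<r<r_1$, there are $g_y\in\mathcal Z$ and $A_y\in[-C,C]$ such that*
$$\frac r{(r+d(\cdot,y))^3}\,\hat\omega\le\varepsilon\hat\omega+A_y\gamma+dd^cg_y,\qquad \sup_Xg_y\le C,\qquad \inf_Kg_y\ge C\log r .$$
*They can be chosen piecewise smooth in $y$.*

*Proof.* Fix $x$, and take $r_0$ and $\chi$ from Lemma 6.1. Let $k$ be a fixed cutoff function, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. For $|z(y)|<r_0/4$ and $r<r_0$, set
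$$s=\sqrt{r^2+|z-z(y)|^2},\qquad l_y=k(|z|/r_0)\log\frac{r+s}{r_0}.$$
The complex Hessian of $\log(r+s)$ has eigenvalues $\frac1{2s(r+s)}$ and $\frac r{4s^3}$. The second is the smaller one. Hence, for suitable constants,
$$\frac r{(r+d(\cdot,y))^3}\hat\omega\le\hat C'dd^cl_y+\hat Cr_0^{-2}1_{\{|z|\le r_0\}}\hat\omega+\hat Crr_0^{-3}\hat\omega .$$

The middle term is at most $\hat C\lambda^{-1}\chi$. By Lemma 2.4(2), $\chi\le2\hat\omega+A\gamma+dd^cv$ for some $A$ and $v\in\mathcal Z$. Take $g_y=\hat C'l_y+\hat C\lambda^{-1}v$. Choosing first $\lambda$ large and then $r$ small proves the claim for $y$ near $x$. Finitely many such neighborhoods cover $X$. ∎

*Proof of Theorem 5.1.* Put $\chi=\varepsilon\hat\omega+A_0\gamma+D\eta$. By Corollary 2.3, we can choose $A_0=A_0(\varepsilon,B)$ and a smooth $f_0$ such that
$$\chi+dd^cf_0>0,\qquad\langle f_0\rangle=0.$$
We have no pointwise bound for $f_0$, so we regularize it.

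By Lemma 2.5, the measure $\sigma=|\hat\Delta f_0|\,d\hat V$ satisfies $\sigma(B(x,s))\le Cs^2$ for all $s$. Put $r=c/M$, with $c$ small, and define
$$\Xi(x)=\int\frac r{(r+d(x,y))^3}\,d\sigma(y).$$
Summing over dyadic annuli gives $\Xi\le C$.

Fix finitely many charts, indexed by $j\ge1$, and smooth functions $k_j\ge0$ supported in them, with $\sum k_j^2=1$. Let $f_j$ be the convolution of $f_0$ at scale $r$ in the $j$-th chart. Since $\|\chi\|_{C^1}\le CM$, for small $c$ we have
$$\chi+dd^cf_j\ge-\varepsilon\hat\omega.$$
Averaging (2.2) against the convolution kernels gives
$$|f_j|\le C\int\frac{d\sigma(y)}{(r+d(\cdot,y))^{2}}\le C\log M,\qquad |f_i-f_j|\le\hat C\,\Xi\ \text{ on overlaps}.$$
For the second bound, use $G\le Cd^{-2}$ when $d(x,y)\le\hat Cr$. Otherwise use the gradient bound for $G$ and the fact that both kernels have mass one.

Define the smooth function
$$\tilde f=\varepsilon\log\sum_jk_j^2e^{f_j/\varepsilon}.$$
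Then $|\tilde f|\le C\log M$. The function $\log\sum e^{x_j}$ is convex, and its partial derivatives are nonnegative with sum one. Also $k_j^2dd^c\log k_j^2\ge-\hat C\hat\omega$ where $k_j>0$. Hence
$$\chi+dd^c\tilde f\ge-\varepsilon\big(1+\hat Ce^{\hat C\Xi/\varepsilon}\big)\hat\omega\ge-(\hat C\varepsilon+C_4\Xi)\hat\omega . \tag{6.1}$$
This holds away from the boundaries of the sets $\{k_j>0\}$, and so everywhere by continuity. The last step uses $\Xi\le C$. The constant $C_4$ depends on $\varepsilon$ and $B$, but not on $r$.

Apply Lemma 6.2 with a parameter $\varepsilon'=\varepsilon'(\varepsilon,B)$ so small that $C_4\varepsilon'\sigma(X)\le\varepsilon$. Decrease $c$ so that $r<r_1$, and set
$$f=\tilde f+C_4\int g_y\,d\sigma(y),\qquad A=A_0+C_4\int A_y\,d\sigma(y).$$
Then $f\in\mathcal Z$ and $|A|\le C$. Moreover $f\le C\log M$ on $X$, and $f\ge-C\log M$ on $K$. Integrating the inequality of Lemma 6.2 against $C_4\sigma$ and adding (6.1), we obtain
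$$\hat C\varepsilon\hat\omega+A\gamma+D\eta+dd^cf\ge0 .$$
Since $\hat C$ does not depend on $\varepsilon$, replacing $\varepsilon$ by $\varepsilon/\hat C$ completes the proof. ∎
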